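\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{lemma}[Thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Act}{\mathcal{A}}

\begin{document}
\title{Lengths of arbitrarily many periodic geodesics on a Riemannian $2$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Riemannian $2$-sphere has infinitely many periodic geodesics. The lengths of the first three are bounded in terms of the diameter $d$, but nearly round ellipsoids show that the length of the fourth is not. We prove that this can happen only for spheres whose Lyusternik-Shnirelman widths almost coincide. For every $k$ there are $k$ distinct prime periodic geodesics of length at most $Cd(1/\delta+\sqrt{k/\delta})$. Here $C$ is an absolute constant, and $\delta$ is the relative gap between the length of the shortest simple periodic geodesic and the third width. No assumption on the curvature or the area is made. For each fixed $k\geq 4$ the dependence on $\delta$ is optimal.
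\end{abstract}
\maketitle

\section{Main results.}

Let $M$ be a smooth Riemannian $2$-sphere of diameter $d$. Let $l$ be the length of its shortest simple periodic geodesic. Let $l_3$ be its third Lyusternik-Shnirelman width, that is, the minimax of length over the relative cycles of simple closed curves that are $\Z_2$-homologous to the family of all round circles. Then $l\leq l_3$, and we put
$$\delta=\min\{1,\ l_3/l-1\}.$$
Periodic geodesics are called distinct if their images differ.

\begin{Thm}\label{main}
There is an absolute constant $C$ such that, if $\delta>0$, then for every $k$ the sphere $M$ has $k$ distinct prime periodic geodesics of length at most
$$Cd\left(\frac1\delta+\sqrt{\frac k\delta}\right).$$
\end{Thm}

The case $\delta=0$ needs no estimate: then all geodesics are simple and periodic of length $l$ ([MS]). The theorem can also be read as a count. For every $T\geq Cd/\delta$ there are at least $\delta T^2/(Cd)^2$ prime periodic geodesics of length $\leq T$, after enlarging $C$.

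C. Croke [Cr] bounded the length of one periodic geodesic in terms of $d$. A. Nabutovsky and R. Rotman [NR] bounded two, and Y. Liokumovich, Nabutovsky and Rotman [LNR] found three simple ones of length $\leq 20d$. In particular, $l\leq 20d$. These results stop at three because of a theorem of M. Morse [Mo]: as an ellipsoid with distinct semiaxes tends to the round sphere, the length of its fourth periodic geodesic tends to infinity. Theorem \ref{main} shows that every family of spheres with this behaviour must have $l_3/l\to 1$. It also gives the correct rate.

\begin{Thm}\label{sharp}
There are a constant $c>0$ and ellipsoids with arbitrarily small $\delta>0$ that have only three prime periodic geodesics of length less than $cd/\delta$.
\end{Thm}

For thin spheres the gap is automatically large, and the diameter alone controls the whole sequence.

\begin{Thm}\label{thin}
There is an absolute constant $C$ such that, if the area $A$ of $M$ satisfies $\sqrt A\leq d/1400$, then for every $k$ there are $k$ distinct prime periodic geodesics of length at most $Cd\sqrt k$.
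\end{Thm}

The existence of infinitely many periodic geodesics on $M$ is due to V. Bangert [Ba] and J. Franks [F]. N. Hingston [H] showed that the number $N(T)$ of prime ones of length $\leq T$ grows at least like $T/\log T$, and B. Albach [Al] showed that the growth exponent of $N(T)$ is at least $2$. These are asymptotic statements about a fixed metric, and they do not say how long one has to wait for the fourth geodesic. Theorem \ref{main} implies them, and its proof does not use them.

The proof starts from a shortest simple periodic geodesic $\gamma$. If conjugate points along $\gamma$ are sparse, we look for the satellites of $\gamma$ introduced by S. Angenent [An2]. We replace his Conley index computation by a linking argument for an explicit finite-dimensional family of curves, and we make these curves short by the slicing technique of [Cr] and [LNR]. If conjugate points are frequent, we use Birkhoff's return map, as in [Ba] and [F]. Length is the symplectic action for this map (cf. [ABHS]). The gap $\delta$ yields a fixed point whose action differs from that of the boundary, and this forces twisting (cf. [BHS]). What remains is to bound the actions of the resulting periodic orbits. Depending on the twist at the boundary, we do this by means of P. Le Calvez's transverse foliations [LC] or of M. Schwarz's spectral invariant [Sch].

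\section{Curves transverse to $\gamma$ and the curve-shortening flow.}

{\bf 2.1. Notation.} Fix a shortest simple periodic geodesic $\gamma:\R/l\Z\to M$ of unit speed, and let $K(s)$ be the Gauss curvature at $\gamma(s)$. Its {\it rotation number} $\nu\geq 0$ is defined by the condition that a non-zero solution of $u''+Ku=0$ has $2\nu k+o(k)$ zeros in $[0,kl]$.

For an immersed closed curve $c$, let $i(c)$ be the number of parameter values at which $c$ lies on $\gamma$. Let $m(c)$ be the number of unordered pairs of distinct parameter values with the same image.

Identify $M$ with the unit sphere in $\R^3$ by a diffeomorphism that takes $\gamma(s)$ to the point of the equator with longitude $2\pi s/l$. If a vector $v$ at a point $P$ is not tangent to $\gamma$, then the horizontal part of $P\times v$ is non-zero. Let $\vartheta(v)\in\R/\Z$ be its argument divided by $2\pi$. If $c$ is transverse to $\gamma$, we say that $c$ has {\it type} $(q,w)$, where $q=i(c)/2$ and $w\in\Z$ is the total change of $\vartheta(\dot c)$.

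The type is preserved by regular homotopies transverse to $\gamma$. It is multiplied by $k$ under a $k$-fold covering, and reversal changes the sign of $w$. So a periodic geodesic with $\gcd(q,w)=1$ is prime. For a curve proportional to $(\cos t,\sin t,u(t))$, the horizontal part of $c\times\dot c$ is a positive multiple of $-e^{it}(u+iu')$. Hence:
\begin{equation}\label{type}
\text{a curve $C^1$-close to $\gamma^{\pm k}$ with $2q$ transverse crossings has } w=\pm(k-q).
\end{equation}

{\bf 2.2. The flow.} We use the curvature flow of smooth immersed closed curves. It depends continuously on the initial curve and decreases length at the rate $E=\int\kappa^2ds$. The following facts are taken from [Gr], [An1] and [An2, Sections 3 and 5].

\begin{itemize}
\item[(F1)] The number $i$ does not increase if it is finite. Tangencies with $\gamma$ occur only at isolated times, and $i$ drops at each such time. The same holds for $m$ and self-tangencies.
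\item[(F2)] A solution that exists for all time converges smoothly, along a sequence of times and up to reparametrization, to a periodic geodesic. A simple curve stays simple, and either shrinks to a point or subconverges to a simple periodic geodesic.
\item[(F3)] An {\it $a$-loop} is a subarc whose ends meet at a transverse self-intersection and which bounds an immersed disc with a convex corner and area $<a$. There is $a_0(M)>0$ such that for $a\leq a_0$ a solution that has an $a$-loop keeps one as long as no self-tangency occurs. A non-simple solution without self-tangencies that becomes singular in finite time acquires an $a$-loop for every $a>0$.
\end{itemize}

We also have $\dot E=\int(-2\kappa_s^2+\kappa^4+2K\kappa^2)ds$, and $\max\kappa^2\leq E/L+2\sqrt E\|\kappa_s\|_{L^2}$, where $L$ is the length. So $\dot E\leq C_ME$ as long as $E\leq 1$ and $L\geq l$. Integration gives:

\begin{itemize}
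\item[(F4)] There is $\eta_0>0$ with the following property. If $E<\eta_0$ initially, then $E\leq 1$ as long as the length is at least $l$ and has dropped by less than $\eta_0$.
\end{itemize}

We will twice use the following remark. Let $c_x$ be a compact family of curves. Suppose that for each $x$ there is a time $t_x$ such that, for all $x'$ near $x$, the solution starting at $c_{x'}$ exists at time $t_x$ and has a certain property from then on. Averaging finitely many $t_x$ by a partition of unity gives a {\it continuous} function $t(x)$ such that the solution starting at $c_x$ exists and has this property at time $t(x)$.

{\bf 2.3. Two consequences.}

\begin{lemma}\label{long}
If $\delta>0$, there is a periodic geodesic of type $(1,0)$ and length $\geq(1+\delta)l$.
\end{lemma}

\begin{proof}
Apply the flow to all round circles. If each of them eventually became shorter than $l_3$, the last remark (with $t_x=0$ for very small circles) would deform the whole family below $l_3$. So one solution has length $\geq l_3$ forever, and it subconverges to a simple periodic geodesic $\gamma'$ of length $\geq l_3>l$.

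The initial circle is not $\gamma$, so by (F1) $\gamma'$ meets $\gamma$ at most twice. If it meets $\gamma$ twice, an isotopy preserving $\gamma$ takes it to a great circle, and its type is $(1,0)$. We will use the lemma only when $\nu>0$, and we include this assumption in its statement. The next lemma shows that $\gamma'$ then does meet $\gamma$.
\end{proof}

\begin{lemma}[cf. {[Ba]}]\label{return}
If $\nu>0$, every geodesic ray meets $\gamma$.
\end{lemma}

\begin{proof}
Suppose that a ray avoids $\gamma$. Its limit set $Z$ is a compact union of complete geodesics. It does not touch $\gamma$, because a geodesic that follows $\gamma$ closely past two conjugate points crosses $\gamma$.

As $\nu>0$, the lowest periodic eigenvalue of $-d^2/ds^2-K$ is negative. Push $\gamma$ slightly towards $Z$ along the positive eigenfunction. The result is a simple curve, shorter than $\gamma$, that separates $\gamma$ from $Z$. By the maximum principle it never touches $\gamma$ or $Z$ under the flow. It cannot shrink to a point, since a small ball contains no complete geodesic. So it subconverges to a simple periodic geodesic shorter than $\gamma$, which is impossible.
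\end{proof}

\section{Short periodic geodesics when conjugate points along $\gamma$ are sparse.}

\begin{Pro}\label{slow}
If $\nu<1/3$, then for every $k$ there are $k$ distinct prime periodic geodesics of length $\leq Cd\sqrt k$, where $C$ is an absolute constant.
\end{Pro}

{\bf 3.1. Short meridians or a pair of pants.} Let $D$ be one of the two discs bounded by $\gamma$. {\it Polar coordinates} $(s,z)\in\R/l\Z\times[0,1]$ on $D$ are given by a diffeomorphism from the closed unit disc, on which $1-z$ is the radius and $2\pi s/l$ is the angle. We require them to agree with the Fermi coordinates of $\gamma$ near $z=0$. The curves $s=const$ are called meridians.

\begin{lemma}\label{slice}
Either $D$ has polar coordinates with all meridians of length $\leq Cd$, or $D$ contains a pair of pants bounded by $\gamma$ and two other simple periodic geodesics of length $\leq 42d$.
\end{lemma}

\begin{proof}
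By a convex polygon we mean a disc bounded by a broken geodesic whose interior angles are $\leq\pi$ and are not all equal to $\pi$. In the polygons below every point is within distance $d$ of the boundary. The Birkhoff shortening process gives the following alternative for such a polygon of perimeter $L$ ([LNR, Section 3.1 and Lemma 3.1]). Either its interior contains a simple periodic geodesic of length $\leq L$, or it can be {\it sliced}. The latter means that for any two boundary points it is swept out by simple arcs of length $\leq 2L+3d$ that join these points and are otherwise disjoint.

The simple periodic geodesics of length $\leq 20d$ in the closed disc $D$ form a compact set containing $\gamma$. Choose one, $\sigma$, that bounds a disc $D_*\subset D$ of least area. Let $L$ be its length. We cut $D_*$ into two or three convex polygons of perimeter $\leq 20d$.

If $L\leq 6d$, take a point of $D_*$ farthest from $\sigma$. Two or three minimizing segments from it to $\sigma$ divide the full angle into parts $\leq\pi$. They meet $\sigma$ orthogonally and cut $D_*$ into convex triangles of perimeter $\leq 8d$.

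If $L>6d$, divide $\sigma$ into three equal arcs. By the Knaster-Kuratowski-Mazurkiewicz lemma, some point of $D_*$ has a nearest boundary point on each of them. Two of these three points divide $\sigma$ into arcs of length $\leq 2L/3$. A shortest path between them in $D_*$ has length $\leq 2d<L/3$. It is therefore a geodesic chord, and it cuts $D_*$ into two convex polygons of perimeter $<L$.

By the choice of $\sigma$, all these polygons can be sliced. If $\sigma\ne\gamma$, the two geodesics are disjoint. In this case cut the annulus between them along a shortest connecting segment. We obtain a convex quadrilateral of perimeter $\leq 42d$. If it contains a simple periodic geodesic of length $\leq 42d$, we have the required pair of pants.

Otherwise $D$ is the union of at most four polygons that can be sliced. Sweep them out one after another, starting with the quadrilateral and ending with a polygon that contains the end of the connecting segment. Then retract that segment. This contracts $\gamma$ through nested loops based at a point of $\gamma$. Each loop consists of one slicing arc and of parts of edges of the polygons, each used at most twice, so its length is $\leq Cd$. As in [LNR, Sections 3.3 and 3.4], an arbitrarily small perturbation separates the loops, and we smooth them into a foliation.

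Place the pole next to the base point, and join the points of $\gamma$ to it by disjoint paths running in one direction along a thin collar of $\gamma$. The first of these paths is almost constant, and the last is almost all of $\gamma$. The loops fill the gap between these two. This gives the meridians.
\end{proof}

{\bf 3.2. Satellites of bounded length.}

\begin{Pro}\label{sat}
Suppose that both discs bounded by $\gamma$ have polar coordinates with meridians of length $\leq R$. Let $p,q$ be coprime positive integers with $\nu<q/p<1/2$. Then there is a periodic geodesic of type $(q,p-q)$ and length $\leq 3pl+5qR$.
\end{Pro}

\begin{proof}
{\bf Step 1. A family of short curves.} Combine the two coordinate systems into one, with $z\in[-1,1]$. Let $\chi:\R\to(-1,1)$ be an odd increasing diffeomorphism equal to the identity near $0$. For a function $u$ on $\R/pl\Z$, let $\Gamma(u)$ be the closed curve $s\mapsto(s,\chi(u(s)))$.

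Let $V_0$ be the $(2q-1)$-dimensional space of trigonometric polynomials of degree $<q$ on $\R/pl\Z$, and let
$$V=\{v_0+t\cos(2\pi qs/pl)\ :\ v_0\in V_0,\ t\geq 0\}.$$
If $v\in V\setminus V_0$, then $v$ and the differences $v(\cdot+jl)-v$, $0<j<p$, are non-zero and have at most $2q$ zeros with multiplicity. Therefore
\begin{equation}\label{counts}
i(\Gamma(v))\leq 2q,\qquad m(\Gamma(v))\leq q(p-1).
\end{equation}

We claim that $\chi$ can be chosen so that $\Gamma(v)$ has length $\leq 3pl+5qR$ for every $v\in V$ that has a zero. Let $\Lambda$ bound $|\partial_s|$, $|\partial_z|$ and the $s$-derivative of $|\partial_z|$. Take $z_0$ so small that $|\partial_s|\leq 2$ for $|z|\leq z_0$ and for $|z|\geq 1-z_0$. Decreasing $z_0$ if necessary, take $\mu>0$ with $\Lambda(2z_0+\mu)\leq R/4$ and $\Lambda\mu\leq l$.

If $v$ has a zero, the polynomials $v\pm1$ have sup norm $\geq 1$. By compactness of the unit sphere in the space of polynomials of degree $\leq q$, there is $b>0$ such that the set $\{1\leq|v|\leq 1+b\}$ has measure $\leq\mu$ for all such $v$. Choose $\chi$ with $\chi(1)=z_0$ and $\chi(1+b)=1-z_0$.

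Along $\Gamma(v)$ we then have $\int|\partial_s|\,ds\leq 2pl+\Lambda\mu\leq 3pl$. The function $v$ has at most $2q$ intervals of monotonicity. Each of them contributes at most $R+\Lambda(2z_0+\mu)$ to $\int|\partial_z|\,|dz|$ in each of the two discs. The claim follows.

{\bf Step 2. A barrier.} Let $W$ be the span of the first $2q-1$ eigenfunctions of $\mathcal L=-d^2/ds^2-K$ on $\R/pl\Z$, and let $\Pi$ be the orthogonal projection onto $W$. We use the oscillation theory of Hill's equation. The space $W$ is invariant under the shift by $l$. The remaining eigenfunctions have at least $2q$ zeros, and their eigenvalues are positive because $\nu<q/p$.

Every non-zero $u$ with $\Pi u=0$ has at least $2q$ zeros. Indeed, the equation $\partial_tu=-\mathcal Lu$ does not increase the number of zeros, and after normalization its solution tends to an eigenfunction orthogonal to $W$. In particular, $\Pi:V_0\to W$ is an isomorphism.

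For a small $\epsilon>0$ let $\Sigma$ be the set of all curves that, up to reparametrization, have the form $\Gamma(u)$ with
$$\Pi u=0,\qquad \|u\|_{C^1}=\epsilon.$$
Applying the bound on zeros to $u$ and to $u(\cdot+jl)-u$, we see that $i\geq 2q$ and $m\geq q(p-1)$ on $\Sigma$.

The length of $\Gamma(u)$ is $pl+\frac12\langle\mathcal Lu,u\rangle+O(\epsilon\|u\|^2_{H^1})$. So on $\Sigma$ it is at least $pl+c\|u\|^2_{H^1}$ for some $c>0$. If also $E\leq 1$, then $u$ is bounded in $H^2$, and $\|u\|_{C^1}=\epsilon$ bounds $\|u\|_{H^1}$ from below. Hence there is $\eta\in(0,\eta_0)$ such that the curves of $\Sigma$ with $E\leq1$ have length $\geq pl+\eta$.

Choose $a\leq a_0$ smaller than the areas of the two caps $|z|\geq 2\epsilon$. A curve $\Gamma(u)$ with $\|u\|_{C^1}<2\epsilon$ has no $a$-loops. Indeed, each of its closed subarcs winds along $\gamma$, so an immersed disc bounded by it covers one of the caps.

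Call a curve {\it safe} if the solution starting at it never meets $\Sigma$. The following curves are safe.
\begin{itemize}
\item[(a)] Curves with $i<2q$ or $m<q(p-1)$. This follows from (F1).
\item[(b)] Curves without self-tangencies that have $m=q(p-1)$ and an $a$-loop. By (F3) the solution avoids a neighbourhood of $\Sigma$ up to its first self-tangency, and afterwards (a) applies.
\item[(c)] Curves of length $<pl+\eta$ with $E<\eta$. If the solution reached $\Sigma$, its length would have dropped by less than $\eta$. By (F4) it would have $E\leq 1$, and hence length $\geq pl+\eta$.
\end{itemize}
Conditions (b) and (c) are open in the smooth topology. So is (a) at curves for which the relevant intersections are transverse.

{\bf Step 3. The boundary of the family is safe.} Let $B=\{v\in V:\|v\|\leq\rho\}$. We claim that $\Gamma(v)$ is safe for all $v\in\partial B$ if $\rho$ is large. For $v=0$ this is (c), and for the other $v\in V_0$ it is (a). By (a), it remains to consider $v$ with $\|v\|=\rho$ for which both inequalities in \eqref{counts} are equalities. All zeros of $v$ and of the differences $v(\cdot+jl)-v$ are then simple.

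Some interval $I$ between consecutive zeros of $v$ has length $\geq pl/(2q)>l$. Say $v>0$ on $I$. The function $v(s+l)-v(s)$ is positive when $s$ is the left end of $I$, and negative when $s+l$ is the right end. So there is $s_0$ with
$$[s_0,s_0+l]\subset I,\qquad v(s_0+l)=v(s_0),\qquad v'(s_0+l)<v'(s_0).$$
The corresponding subarc of $\Gamma(v)$ bounds a disc around the pole with a convex corner.

On $[s_0,s_0+l]$ the function $v/\|v\|$ has a positive lower bound independent of $v$. Otherwise a non-zero limit of such functions would vanish somewhere on the limit interval. This limit has at most $2q$ zeros with multiplicity, so all of them are limits of zeros of $v$, and none lies in the interior of the limit of $I$. It would thus vanish at $s_0$ or $s_0+l$, hence at both, and the length of $I$ would tend to $l$. This is impossible.

Consequently, for large $\rho$ the disc has area $<a$, and (b) applies.

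{\bf Step 4. Linking.} Suppose that the required geodesic does not exist. We claim that every solution starting at $\Gamma(v)$, $v\in B$, reaches the interior of the set of safe curves. This is clear if $v=0$. By (F1) it is also clear if the solution ever satisfies (a).

Otherwise $i=2q$ and $m=q(p-1)$ at all times, and no tangency occurs. If the solution becomes singular, then (F3) gives (b). If not, it subconverges to a periodic geodesic, whose length is $\leq 3pl+5qR$ by Step 1. The solution has type $(q,p-q)$ throughout, by \eqref{type} applied to $\Gamma(tv)$ with small $t>0$. By our assumption the limit must therefore be a cover $\gamma^{\pm k}$. Then $k-q=\pm(p-q)$, so $k\leq p$, and the solution satisfies (c) at some time. This proves the claim.

The remark in Section 2.2 now gives a continuous function $t(v)$ such that the solution starting at $\Gamma(v)$ is not in $\Sigma$ at time $t(v)$. For $(v,\theta)\in B\times[0,1]$ consider this solution at time $\theta t(v)$. On the open set where it has the form $\Gamma(u)$ with $\|u\|_{C^1}<2\epsilon$, put
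$$f(v,\theta)=(\Pi u,\ \|u\|_{C^1}-\epsilon)\in W\oplus\R.$$
Since $u$ is determined up to shifts by multiples of $l$, this is a continuous section of a vector bundle of rank $2q=\dim B$.

The zero set of $f$ is the preimage of the closed set $\Sigma$, so it is compact. It avoids $\partial B\times[0,1]$ by Step 3, and it avoids $B\times\{1\}$. Hence the mod $2$ degree of $f$ on $B\times\{0\}$ vanishes. But $\Pi|_{V_0}$ is an isomorphism, so $f$ has exactly one zero there, of local degree $\pm1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slow}]
Apply Lemma \ref{slice} to both discs. If both have short meridians, apply Proposition \ref{sat} to all coprime pairs with $2q<p<3q$. There are at least $k$ such pairs with $q\leq C\sqrt k$, and they give distinct prime geodesics of length $\leq Cqd$.

Otherwise we have a pair of pants with geodesic boundary curves $\gamma,\sigma_1,\sigma_2$. Join $\sigma_1$ to $\sigma_2$ inside it by a path of length $\leq Cd$: take a minimizing segment in $M$ and replace its excursions out of the pants by boundary arcs. For coprime positive integers $a,b$ we get a loop $\sigma_1^a\sigma_2^b$ of length $\leq C(a+b)d$. A shortest curve in its free homotopy class in the pants is a periodic geodesic with homology class $(a,b)$. These geodesics are prime and distinct, and at least $k$ of them have $a+b\leq C\sqrt k$.
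\end{proof}

\section{Short periodic geodesics when conjugate points along $\gamma$ are frequent.}

In this case the bounds involve only $l$.

\begin{Pro}\label{fast}
Let $\nu\geq 1/3$ and $\delta>0$. There is an open interval $J$ of length $\geq\delta/4$ with the following property. For every $Q$ one can assign to the reduced fractions $r/q\in J$ with $q\leq Q$ different oriented prime periodic geodesics of length $\leq 10ql$.
\end{Pro}

{\bf 4.1. The return map.} Consider the unit vectors at the points $\gamma(s)$ that make an angle $\theta\in[0,\pi]$ with $\dot\gamma$ and point into the northern disc. With $x=s/l$ and $y=l(1-\cos\theta)$ they form the annulus $\mathbb A=\R/\Z\times[0,2l]$.

By Lemma \ref{return}, the first return map $\phi$ of the geodesic flow and the return time $\tau$ are defined on the interior of $\mathbb A$. In the coordinates $(s,\theta)$ both extend smoothly to the boundary, where $\phi$ takes a point to its second conjugate point. To see this, divide the signed distance from $\gamma$ by $\sin\theta$ and apply the implicit function theorem (cf. [ABHS]). The first variation formula gives
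\begin{equation}\label{exact}
\phi^*\lambda-\lambda=d\tau,\qquad \lambda=\cos\theta\,ds=(l-y)\,dx.
\end{equation}

The function $\vartheta-x$ is constant on the interior of $\mathbb A$. So the total change $\Delta$ of $\vartheta$ along a return arc is the horizontal displacement of a lift of $\phi$. A periodic orbit of period $q$ is a periodic geodesic of length $\sum\tau$ and type $(q,\sum\Delta)$, the sums being taken over the orbit. The computation that gave \eqref{type} shows that
\begin{equation}\label{bdry}
\tau=l+l\Delta\ \text{ for } y=0,\qquad \tau=l-l\Delta\ \text{ for } y=2l.
\end{equation}
The rotation numbers of the lift on these two circles are $\alpha$ and $-\alpha$, where $\alpha=1/\nu-1\leq 2$.

A Hamiltonian $H_t$ generates the flow $\dot x=\partial_yH$, $\dot y=-\partial_xH$. Its time-one map satisfies \eqref{exact} with
\begin{equation}\label{ham}
\tau=\int_0^1\big((l-y)\dot x+H\big)\,dt.
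\end{equation}
The functions $\tau$ and $\Delta$ add under composition of maps.

The next lemma straightens $\phi$ near the boundary. Let $U_\epsilon$ be the union of the strips $y\leq\epsilon$ and $y\geq 2l-\epsilon$.

\begin{lemma}\label{modify}
Given $Q$, a finite set of interior periodic orbits of $\phi$, and a small $\epsilon>0$, there is a diffeomorphism $\psi$ of $\mathbb A$, with functions $\tau,\Delta$ satisfying \eqref{exact} and \eqref{bdry}, such that:
\begin{itemize}
\item[(i)] Near the two boundary circles $\psi$ is the rotation by $\alpha'$ and by $-\alpha'$ respectively. Here $\alpha'$ is rational with denominator $>Q$, and $|\alpha'-\alpha|<\epsilon$.
\item[(ii)] For some $\eta\in(0,\epsilon)$ we have $\psi(U_\eta)\subset U_\epsilon$, and $|\Delta\mp\alpha|<\epsilon$ on the two components of $U_\eta$.
\item[(iii)] The orbits of $\psi$ of period $\leq Q$ that are not contained in $U_\eta$ correspond injectively to orbits of $\phi$ with the same period, $\sum\tau$ and $\sum\Delta$. The given orbits are unchanged.
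\end{itemize}
\end{lemma}

\begin{proof}
We treat $y=0$; the other circle is symmetric. The map $\phi$ is smooth in $(x,\rho)$, where $\rho=\sqrt y$. So are the flows of the Hamiltonians $y\,k_t(x,\rho)$ with $k_t$ smooth and supported near $y=0$. By \eqref{ham}, composition with such flows preserves \eqref{bdry}.

Let $f$ be the lifted boundary map and let $h=\frac1n\sum_{j<n}(f^j-j\alpha)$. Then $h\circ f-h=(f^n-id)/n$ tends uniformly to $\alpha$. Conjugate $\phi$ by a flow of the above kind that induces $h$ on the boundary and is supported in a very thin strip. We may thus assume that $|f(x)-x-\alpha|<\epsilon'$, where $\epsilon'$ is much smaller than $\epsilon$. Choose $\alpha'$ within $\epsilon'$ of $\alpha$.

Near $y=0$ we connect the rotation by $\alpha'$ to $\phi$ through area-preserving maps in two stages. First use $(x,y)\mapsto(f_t(x),y/f_t'(x))$, where $f_t$ interpolates linearly between $x+\alpha'$ and $f$. Then use the conjugates of $\phi$ by the scalings $\rho\mapsto t\rho$, $0<t\leq1$, which extend smoothly to $t=0$. This isotopy is generated by a Hamiltonian $y\,k_t$. On the boundary $|k_t|\leq 2\epsilon'$ during the first stage and $k_t=0$ during the second.

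Multiply this Hamiltonian by $\beta(y/\eta')$, where $\beta$ is a fixed cut-off function, and compose $\phi$ with the inverse of the resulting map. The cut-off flow has horizontal speed $O(\epsilon')+o(1)$ as $\eta'\to0$. This gives (i), and it gives (ii) if first $\eta$ and then $\eta'$ is small. An orbit that enters the modified zone stays in $\{y=O(\eta')\}$ for $Q$ steps, which gives (iii).
\end{proof}

{\bf 4.2. Fixed points with action below that of the boundary.} Collapse the circle $y=2l$ to a point $o$. We obtain a disc $\mathbb D$, on which $\lambda_0=(2l-y)dx$ is a smooth primitive of the area form. Winding in the direction of increasing $x$ is counted as positive. The next lemma rests on the monotonicity of the action along Le Calvez's foliations (cf. [HLS]).

\begin{lemma}\label{source}
Let $F$ be an area-preserving diffeomorphism of $\mathbb D$ that fixes an interior point $z$. Let $\tilde F$ be a lift of $F$ to the universal cover of $\mathbb D\setminus\{z\}$. Assume that near the boundary $\tilde F$ is the translation of $x$ by a rational non-integer $\beta<0$. Define $\Act$ by $d\Act=F^*\lambda_0-\lambda_0$ and $\Act|_{\partial\mathbb D}=2l\beta$. Suppose that one of the following holds:
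\begin{itemize}
\item[(a)] $\Act(z)>0$;
\item[(b)] $F$ is a non-trivial rotation near $z$, and some periodic orbit of $F$ winds positively around $z$ with respect to $\tilde F$.
\end{itemize}
Then $\tilde F$ has a fixed point at whose projection $\Act\leq 0$.
\end{lemma}

\begin{proof}
We may assume that the fixed points of $\tilde F$ project to a finite set. This can be achieved by an arbitrarily $C^\infty$-small perturbation that fixes $z$ and is supported away from the boundary, and in case (b) also away from $z$ and from the given orbit. The conclusion passes to the limit, because in either case the fixed points found cannot tend to $z$.

Collapse $\partial\mathbb D$ to a point $S$. Let $X\supset\{S,z\}$ be a maximal set that is fixed pointwise by some isotopy of the resulting sphere from the identity to $F$ that defines the lift $\tilde F$. The set $X$ is finite, and its points other than $S,z$ lift to fixed points of $\tilde F$. By maximality, no fixed point outside $X$ has a trajectory contractible in the complement of $X$.

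By the main theorem of [LC], this complement has an oriented foliation such that every trajectory is homotopic, with fixed endpoints, to a path positively transverse to the leaves. Since $F$ preserves area, the foliation is gradient-like: each leaf runs from one point of $X$ to a different one ([LC, Section 10]; see also [HLS]).

For a loop avoiding $X$, let $n_P$ be its winding number around $P\in X$, with $n_S=0$. We orient the leaves so that, for a leaf from $P$ to $P'$, every positively transverse loop satisfies $n_P\geq n_{P'}$, with strict inequality if the loop meets the leaf.

Take a periodic orbit so close to $S$ that its whole trajectory stays near $S$. Its winding numbers $n_P$, $P\neq S$, are equal and negative. So a leaf that meets the corresponding transverse loop starts at $S$. Let $P\in X$ be the other end of this leaf. Then
\begin{equation}\label{wind}
n_P\leq 0\ \text{ for every positively transverse loop.}
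\end{equation}
In case (b) it follows that $P\neq z$.

Almost every point is recurrent. A long piece of its trajectory that returns close enough, closed up by a short arc, is homotopic to a positively transverse loop. By \eqref{wind} and the ergodic theorem, the integral over $\mathbb D$ of the angular displacement around $P$ is $\leq0$. This integral is the flux of area through an arc from $\partial\mathbb D$ to $P$, and by Stokes' theorem it equals $\Act(P)$. (For example, if $P=o$ and $F$ is generated by $H(y)$ with $H(0)=0$, both numbers are $H(2l)$.)

So $\Act(P)\leq0$. In particular $P\ne z$ in case (a) as well, and $P$ is the required point.
\end{proof}

{\bf 4.3. Fixed points in the presence of a twist at the boundary.}

\begin{lemma}\label{sink}
Let $\psi$ be as in Lemma \ref{modify}, and let $0<r/q<\alpha'$. Suppose that $\tau\leq L$ at all fixed points of $\psi$ with $\Delta=0$. Then $\psi^q$ has a fixed point with $\sum\Delta=r$ and $\sum\tau\leq qL+2rl$.
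\end{lemma}

\begin{proof}
Take a function of $y$ equal to $l+\alpha'y$ near $y=0$ and to $l+\alpha'(2l-y)$ near $y=2l$. By \eqref{bdry} and \eqref{ham}, its time-one map agrees with $\psi$ near $\partial\mathbb A$, together with $\Delta$ and $\tau$. So the two maps differ by a compactly supported Hamiltonian diffeomorphism. Hence $\psi$ is generated by a Hamiltonian $H_t$ that has this form near $\partial\mathbb A$, and \eqref{ham} holds for $H$.

Embed $\mathbb A$ into the torus $\R/\Z\times\R/4l\Z$. Let $Y(y)\geq-l$ be a smooth function on the torus that equals $y$ near $\mathbb A$. Extend $H$ smoothly to the rest of the torus as a function of $y$ with
$$H\leq l+\alpha'\min\{Y,0\}\quad\text{outside }\mathbb A.$$

We use the spectral invariant $c(G)$ of a Hamiltonian $G$ on the torus that is associated with the fundamental class [Sch]. It has the following properties.
\begin{itemize}
\item It is the action $\int(G-y\dot x)dt$ of a contractible $1$-periodic orbit of $G$.
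\item $c(G)-c(G')\leq\max(G-G')$, and $c(G)=\max G$ if $G$ is autonomous and $C^2$-small.
\item $c(G\#G')\leq c(G)+c(G')$, where $G\#G'$ generates the composition of the two flows.
\end{itemize}
If $G'=G'(y)$ has only two critical values, then $c(tG')$ is continuous in $t$ and equals $t\max G'$ or $t\min G'$. So $c(G')=\max G'$. Comparing with such functions, we see that $c(G)\geq b$ whenever $G_t\equiv b$ on a circle $y=const$.

Let $G=H\#\dots\#H\#(-rY)$, with $q$ copies of $H$. Outside $\mathbb A$ and near $\partial \mathbb A$ we have $G=qH-rY$. For small $y>0$ this equals $ql+(q\alpha'-r)y$, so $c(G)>ql$. Outside the interior of $\mathbb A$ we have $G\leq ql$, and the contractible orbits there are constant. Thus $c(G)$ is the action of an orbit in the interior of $\mathbb A$.

Such an orbit gives a fixed point of $\psi^q$ with $\sum\Delta=r$. The rotation generated by $-ry$ contributes nothing to its action, so \eqref{ham} gives $c(G)=\sum\tau-rl$. The same argument with $q=1$, $r=0$ shows that $c(H)\leq L$. Therefore
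$$\textstyle\sum\tau-rl=c(G)\leq q\,c(H)+c(-rY)\leq qL+rl.\qedhere$$
\end{proof}

{\bf 4.4. Proof of Proposition \ref{fast}.} Put $\alpha^+=\max\{\alpha,0\}\leq2$. In each of three cases we first specify $J$. For a given $Q$ we then fix one map $\psi$ from Lemma \ref{modify}, with $\epsilon$ small compared with the distances from the finitely many fractions in question to the ends of $J$.

In the first two cases we choose a fixed point $z$ of $\psi$ in $\mathbb D$. Lift $\psi$ to the universal cover of $\mathbb D\setminus\{z\}$ so that it is the translation by $\alpha'$ near the boundary. We apply Lemma \ref{source} to $F=\psi^q$ and to the $q$-th power of this lift followed by $r$ negative deck translations. Then $\beta=q\alpha'-r$. Since $\lambda_0=\lambda+l\,dx$, formulas \eqref{exact} and \eqref{bdry} give
\begin{equation}\label{act}
\Act=\textstyle\sum\tau+l\sum\Delta-ql-2rl,
\end{equation}
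where the sums are taken over $q$ iterations. A fixed point of $\tilde F$ gives an orbit of $\psi$ that winds $r$ times around $z$ in $q$ steps. Its least period is $q$, because $\gcd(r,q)=1$, and different fractions give different orbits.

{\it Case 1. Some periodic geodesic has type $(q_0,w_0)$ with $|w_0|>4q_0$.} Orient it so that $w_0>0$, and keep its orbit unchanged in Lemma \ref{modify}. Take $J=(3,4)$ and $z=o$. Then $\beta<0$, and hypothesis (b) of Lemma \ref{source} holds. We get an orbit with $\sum\Delta=r$, and by \eqref{act} it has $\sum\tau\leq(q+r)l\leq5ql$. It is not contained in $U_\eta$, since $|\alpha|\leq2$. So it gives a geodesic.

{\it Case 2. Case 1 does not hold, and some periodic geodesic of type $(1,0)$ has length $l'$ with $(l'-l)/(2l)\geq\alpha^++\delta/4$.} Let $z$ be the corresponding fixed point. Keep it unchanged, and take $\epsilon$ so small that $z\notin U_\epsilon$. Take $J=(\alpha^+,\alpha^++\delta/4)$. Then $\beta<0$ and $\Act(z)=q(l'-l)-2rl>0$, so hypothesis (a) holds.

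We check that the resulting orbit is not contained in $U_\eta$. The point $o$ winds around $z$ as many times as $z$ winds around $o$, that is, zero times. By Lemma \ref{modify}(ii), every periodic orbit in the component of $U_\eta$ around $o$ also has winding zero. A periodic orbit in the other component winds around $z$ as it does around $o$, at a rate within $\epsilon$ of $\alpha$. Neither rate equals $r/q$.

So the orbit gives a geodesic. As Case 1 does not hold, $\sum\Delta\geq-4q$. By \eqref{act} its length is at most $5ql+2rl\leq10ql$.

{\it Case 3. Neither Case 1 nor Case 2 holds.} Then every periodic geodesic of type $(1,0)$ has length less than $(1+2\alpha^++\delta/2)l\leq 11l/2$. By Lemma \ref{long} one of them has length $\geq(1+\delta)l$. Hence $\alpha>\delta/4$.

Take $J=(0,\delta/4)$. For small $\epsilon$, neither the fixed points with $\Delta=0$ nor the orbits with mean displacement $r/q$ are contained in $U_\eta$. Lemma \ref{sink} with $L=11l/2$ gives a geodesic of type $(q,r)$ and length $\leq6ql$. These geodesics are prime and have different types. \hfill$\Box$

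\section{Proofs of the main results.}

\begin{proof}[Proof of Theorem \ref{main}]
If $\nu<1/3$, apply Proposition \ref{slow}. Suppose that $\nu\geq1/3$. The Farey sequence of order $Q$ has at least $const\ Q^2$ terms, and its discrepancy is $O(1/Q)$ ([N]). So there are absolute constants $c_1,C_1>0$ such that for $Q\geq C_1/\delta$ every interval of length $\delta/4$ contains at least $c_1\delta Q^2$ reduced fractions with denominator $\leq Q$.

Take $Q=\lceil C_1/\delta+\sqrt{2k/(c_1\delta)}\,\rceil$. Proposition \ref{fast} gives $2k$ oriented prime periodic geodesics, and hence $k$ distinct ones. Their lengths are at most $10Ql\leq200Qd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Consider the ellipsoid with semiaxes $1$, $1+\epsilon$, $1+2\epsilon$. By Morse's theorem [Mo], for small $\epsilon$ its only prime periodic geodesics of length $<7$ are the three principal ellipses. The three Lyusternik-Shnirelman widths are therefore distinct and equal to the lengths of these ellipses. So $\delta$ is comparable to $\epsilon$.

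The return map of the round sphere is the identity. Hence in the coordinates $(x,\theta)$ the lifted return map of the ellipsoid is $id+v$, where $\|v\|_{C^1}\leq C\epsilon$. The return times are close to $2\pi$.

Along an orbit, the successive displacements satisfy $|v_{j+1}-v_j|\leq C\epsilon|v_j|$. If $c$ is small, then $|v_j-v_0|\leq|v_0|/2$ for all $j\leq c/\epsilon$. So, if $v_0\neq0$, the sum of the first $q\leq c/\epsilon$ displacements is non-zero and has norm less than $1$. Thus an orbit of period $\leq c/\epsilon$ is a fixed point, and gives a principal ellipse. All other prime periodic geodesics have length at least $c/\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
By [LNR, Theorem 1.3], $l\leq d+700\sqrt A\leq 3d/2$. Exactly one round circle passes through three given points, and this number modulo $2$ depends only on the homology class of the family. So every cycle in the definition of $l_3$ contains a curve through two points at distance $d$, and $l_3\geq2d$. Hence $\delta\geq1/3$, and Theorem \ref{main} applies.
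\end{proof}

\section{Concluding remarks.}

The two halves of the proof give somewhat more than Theorem \ref{main}. The gap is needed in only one of them, and the diameter only in the other.

\begin{Thm}
Let $\nu$ be the rotation number of a shortest simple periodic geodesic of $M$. For every $k$ there are $k$ distinct prime periodic geodesics whose lengths do not exceed
\par\noindent (i) $Cd\sqrt k$, if $\nu<1/3$;
\par\noindent (ii) $Cl\,(1/\delta+\sqrt{k/\delta})$, if $\nu\geq1/3$ and $\delta>0$.
\end{Thm}

No attempt was made to optimize $C$. The methods are two-dimensional. Spheres of higher dimension are now also known to have infinitely many periodic geodesics ([O]). This paper does not address M. Gromov's question whether the diameter bounds the length of even the first of them.

\end{document}
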